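\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\newcommand{\ee}{\varepsilon}
\newcommand{\ff}{\mathbf F}
\newcommand{\bbb}{\mathbf B}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}

\title[Linearized Monge-Amp\`ere equations without determinant bounds]
{H\"older estimates and a maximum principle for linearized Monge-Amp\`ere equations without bounds on the determinant}
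\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study linearized Monge-Amp\`ere equations in divergence form when the Hessian determinant of the potential satisfies no pointwise bound and no doubling condition. In dimension three, we prove that the interior H\"older estimate of Caffarelli and Guti\'errez holds as soon as the reciprocal of the determinant is in $L^q$ for some $q>1$. The estimate fails for $q<1$, and it fails for every finite $q$ in dimensions $n\geq4$. In every dimension, we prove a maximum principle for data in divergence form whose constant is the Dini integral of the gradient of the potential. For $n\geq 3$, no non-Dini modulus of continuity suffices. Applications include a Harnack inequality and the uniform Lipschitz stability of optimal transport potentials.
\end{abstract}

\maketitle

\section{Introduction and Statements of the Main Results}

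By a \emph{potential} we mean a smooth function $\varphi$ with $D^2\varphi>0$ on a convex domain in $\R^n$, $n\geq2$. Put
\[
\mu=\det D^2\varphi,\qquad \Phi=\mu\,(D^2\varphi)^{-1}.
\]
This paper concerns a priori estimates for weak solutions of
\begin{equation}\label{eqn}
-\dv(\Phi Du+u\bbb)=f-\dv\ff .
\end{equation}
The usual hypothesis in this subject is
\begin{equation}\label{pinch}
0<\lambda\leq\mu\leq\Lambda .
\end{equation}
Our aim is to determine what survives when \eqref{pinch} is dropped. We measure the data by the $L^\infty$ norms of $\bbb/\mu$, $f/\mu$ and $\ff/\mu$, which are always assumed finite. Under \eqref{pinch} this means that the data are bounded.

\subsection{Linearized Monge-Amp\`ere Equations}
Caffarelli and Guti\'errez \cite{CG} proved the Harnack inequality and the H\"older estimate for $\dv(\Phi Du)=0$ under \eqref{pinch}, and more generally under an $A_\infty$ type condition on $\mu$. See Maldonado \cite{M} for doubling measures, and Le \cite{Le24} for an account of the theory. In the plane, Wang and Zhou \cite{WZ} obtained $C^{1,\alpha}$ estimates under \eqref{pinch}. These hypotheses control $\mu$ at every scale, and through it the shape of every section of $\varphi$.

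Data in divergence form arise when $\mu$ is transported. If $\partial_t\mu+\dv(\mu\mathbf v)=0$, then $u=\partial_t\varphi$ solves
\begin{equation}\label{diveq}
\dv(\Phi Du)=\dv\ff
\end{equation}
with $\ff=-\mu\mathbf v$. Thus $|\ff|/\mu$ is the speed of the transport. In the periodic semigeostrophic equations it is bounded whatever the density is.

H\"older estimates for \eqref{diveq} are due to Loeper \cite{Lo} when $\mu$ is nearly constant, and to Le \cite{LeSG} under \eqref{pinch} when $n=2$. In higher dimensions, additional integrability conditions involving $D^2\varphi$ were used by Le \cite{Le24}, Wang \cite{W} and Gu--Le \cite{GL}. Kim \cite{K}, whose paper is our starting point, treated equations with drifts under such a condition. For \eqref{diveq}, the additional condition was recently removed by Cui, Gu, Le, Wang and Zhou \cite{CGLWZ}, through an $L^1$ bound for the gradient of the Green's function. Their work is the closest to ours. All of these results use both inequalities in \eqref{pinch}.

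\subsection{The Main Results}
Consider potentials on $B_2$ such that, for some positive $t_0$, $q$ and $A$,
\begin{equation}\label{hyp}
|\varphi|+|D\varphi|\leq1,\qquad
S(x,t_0)\subset B_{3/4}\ \text{ for all }x\in B_{1/2},\qquad
\int_{B_2}\mu^{-q}\,dx\leq A .
\end{equation}
Here $S(x,t)$ is the section defined in \eqref{sec}. The first condition is a normalization. The second is the customary requirement that sections be compactly contained in the domain, and it is imposed at one height only.

\begin{theorem}[H\"older estimates]\label{thm:holder}
Let $n=3$ and $q>1$, or $n=2$ and $q>0$. Let $\varphi$ satisfy \eqref{hyp}, and let $u\in W^{1,2}(B_1)\cap L^\infty(B_1)$ solve \eqref{eqn} in $B_1$.
\begin{enumerate}
\item[(a)] If $\bbb=\ff=0$, then
\[
[u]_{C^{\gamma_0}(B_{1/2})}\leq C\left(\norm{u}_\infty+\norm{f/\mu}_\infty\right),
\qquad \gamma_0=1-\frac{n(q+1)}{4q+2}>0,
\]
where $C=C(q,A,t_0)$.
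\item[(b)] If also $[D\varphi]_{C^\alpha(B_2)}\leq A$ for some $\alpha\in(0,1]$, then for general $\bbb$ and $\ff$,
\[
[u]_{C^{\gamma}(B_{1/2})}\leq C\Big(\big(1+\norm{\bbb/\mu}_\infty\big)\norm{u}_\infty+\norm{\ff/\mu}_\infty+\norm{f/\mu}_\infty\Big),
\]
where $\gamma=\alpha^2\gamma_0/(16n)$ and $C=C(q,\alpha,A,t_0)$.
\end{enumerate}
\end{theorem}

The proof is in Section \ref{s:holder}. In part (a), $\mu$ may be arbitrarily close to a measure with atoms, and $D\varphi$ has no prescribed modulus of continuity. Part (b) rests on the next theorem, which holds in all dimensions and assumes nothing about $\mu$.

\begin{theorem}[Maximum principle]\label{thm:max}
Let $\varphi$ be a potential on $B_{2R}\subset\R^n$, let $\sigma$ be the modulus of continuity of $D\varphi$ there, and put
\[
\mathcal D(R)=\int_0^R\frac{\sigma(r)}r\,dr .
\]
Let $\Omega\subset B_R$ be open, and let $u\in W^{1,2}_{\rm loc}(\Omega)\cap C(\overline\Omega)$ be a subsolution of \eqref{eqn} with $\bbb=0$. Then
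\[
\sup_\Omega u\leq\sup_{\partial\Omega}u+C(n)\left(\norm{\ff/\mu}_\infty+R\norm{f/\mu}_\infty\right)\mathcal D(R).
\]
\end{theorem}

This is proved in Section \ref{s:global}. The hypotheses of both theorems are sharp in the following sense.

\begin{theorem}[Sharpness]\label{thm:sharp}\leavevmode
\begin{enumerate}
\item[(a)] Let $n=3$ and $0<q<1$, or $n\geq4$ and $0<q<\infty$. There are potentials $\varphi_j$ satisfying \eqref{hyp} with fixed $A$ and $t_0$, and smooth functions $u_j$, such that $u_j$ and $\mu_j^{-1}\dv(\Phi_jDu_j)$ are uniformly bounded in $B_1$, but $\{u_j\}$ is not equicontinuous in $B_{1/2}$. If $n\geq5$, one can take $\mu_j\geq c>0$.
\item[(b)] Let $n\geq3$. Let $\sigma_0:[0,1]\to[0,1]$ be concave and nondecreasing, with $\sigma_0(1)=1$ and $\int_0^1\sigma_0(r)\,dr/r=\infty$. There are potentials $\varphi_j$ on $B_2$ whose gradients have modulus of continuity at most $C(n)\sigma_0$ on $[0,1]$, and fields with $|\ff_j|\leq\mu_j$, such that the solutions of \eqref{diveq} in $B_1$ with zero boundary values satisfy $\sup u_j\to\infty$.
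\end{enumerate}
\end{theorem}

The examples are built in Section \ref{s:examples}. In Section \ref{s:harnack} we draw two consequences from the global estimates. The first uses the condition of \cite{CG}:
\begin{equation}\label{Ainf}
\begin{gathered}
\text{for each }\ee_1>0\text{ there is }\ee_2>0\text{ such that, for all sections }S\text{ and all }E\subset S,\\
|E|<\ee_2|S|\quad\text{implies}\quad\textstyle\int_E\mu\,dx<\ee_1\int_S\mu\,dx .
\end{gathered}
\end{equation}

\begin{corollary}[Harnack inequality]\label{cor:harnack}
Let $\varphi$ be a potential on $\R^n$ with bounded sections which satisfies \eqref{Ainf}. Let $S=S(x_0,t)\subset B_R$, and let $u\in W^{1,2}(S)\cap C(\overline S)$ be a nonnegative solution of \eqref{eqn} with $\bbb=0$. Then
\[
\sup_{S(x_0,\tau t)}u\leq C\inf_{S(x_0,\tau t)}u+C\left(\norm{\ff/\mu}_\infty+R\norm{f/\mu}_\infty\right)\mathcal D(R),
\]
where $C$ and $\tau\in(0,1)$ depend only on $n$ and the constants in \eqref{Ainf}.
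\end{corollary}

Here $\mathcal D(R)=O(R^\alpha)$ as $R\to0$, by Caffarelli's $C^{1,\alpha}$ estimate \cite{C91}. The second consequence is nonlinear. Periodic potentials and their modulus $\omega_\varphi$ are introduced in Definition \ref{def:per}; the latter is at most twice the modulus of continuity of $D\varphi$.

\begin{corollary}[Stability]\label{cor:stab}
Let $\rho_0,\rho_1$ be probability measures on $\T^n=\R^n/\mathbb Z^n$, and let $\varphi_i$ be a periodic potential with Monge-Amp\`ere measure $\rho_i$. Then
\[
\osc(\varphi_1-\varphi_0)\leq C(n)\,W_\infty(\rho_0,\rho_1)\int_0^1\frac{\omega_{\varphi_0}(r)}r\,dr ,
\]
where $W_\infty$ is the $\infty$-Wasserstein distance.
\end{corollary}

Nothing is assumed about $\rho_1$. For instance, if $\rho_0$ satisfies \eqref{pinch} and $\rho_1$ is obtained by lumping it on a mesh of size $d$, the potentials differ by $O(d)$ uniformly. For stability in $L^2$, see \cite{DM,LM,R}. For uniform stability when both densities satisfy \eqref{pinch}, see \cite{CGLWZ}.

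\begin{remark}
Abreu's equation and the affine mean curvature equation have the form $\dv(\Phi Dw)=f$ with $w=\mu^{-\beta}$, $\beta>0$. In dimension three, for bounded $f$ and under the first two conditions in \eqref{hyp}, Theorem \ref{thm:holder}(a) gives a H\"older bound for $w$ from a lower bound on $\mu$ alone.
\end{remark}

\begin{remark}
We do not decide two borderline cases of Theorem \ref{thm:holder}: $n=3$ with $q=1$, and $n=4$ with $\mu\geq\lambda$. No sign condition on $\dv\bbb$ is needed here, but the second drift $\mathbf b\cdot Du$ of \cite{K} is not treated.
\end{remark}

\subsection{Related Results for Equations in Divergence Form}
Suppose that the largest eigenvalue of a symmetric coefficient matrix is in $L^{s_1}$ and the reciprocal of the smallest is in $L^{s_2}$. Local boundedness and a Harnack inequality hold when $1/s_1+1/s_2<2/n$ by Trudinger \cite{T}, and when $1/s_1+1/s_2<2/(n-1)$ by Bella--Sch\"affner \cite{BS}. The constants can deteriorate on small balls, so these integrability conditions do not by themselves yield H\"older continuity. For $\Phi$, condition \eqref{hyp} provides only $s_1=1$ and $s_2=q/(q+1)<1$, which is far outside both ranges.

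\subsection{Methods of the Proofs}
We transfer the problem to a torus and use two tools there. Neither involves covering lemmas or the engulfing property of sections.

The first is a weak $L^2$ bound for contact sets (Lemma \ref{lem:contact}). Touching by paraboloids is a familiar device; see Savin \cite{S} and, in the present geometry, Le \cite{LeH}. On the torus the first order term in the Aleksandrov--Bakelman--Pucci inequality integrates to zero, and this gives quadratic decay with an absolute constant. Comparing that decay with the volume of sections of the Legendre transform yields Theorem \ref{thm:holder}(a).

The second is a truncation defined by an obstacle problem (Lemma \ref{lem:trunc}), based on the $L^1$ estimate of Brezis--Strauss \cite{BrS}. The idea of replacing the Calder\'on--Zygmund decomposition by an obstacle problem comes from recent work on weak type inequalities; see \cite{CCLZ,SS} and the references there. Summing over truncation levels gives an $L^1$ gradient inequality, from which Theorems \ref{thm:max} and \ref{thm:holder}(b) follow by duality.

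\section{Preliminaries}

\subsection*{Notation}
Unless otherwise stated, $C$ and $c$ are positive constants depending only on $n$. We also write $\mu$ for the measure $\mu\,dx$, and $\norm g_1=\int|g|\,d\mu$. Since $\Phi$ is divergence free, the operator
\[
Lg:=\mu^{-1}\dv(\Phi Dg)=\tr\big((D^2\varphi)^{-1}D^2g\big)
\]
is symmetric with respect to $\mu$. We put
\begin{equation}\label{sec}
\delta(y,x)=\varphi(y)-\varphi(x)-D\varphi(x)\cdot(y-x),\qquad S(x,t)=\{y:\delta(y,x)<t\}.
\end{equation}
Note that $L\delta(\cdot,x)=n$.

If $\varphi$ and $u$ are replaced by $a\varphi(bx)$ and $u(bx)$, then \eqref{eqn} keeps its form. The ratios $\ff/\mu$ and $\bbb/\mu$ are divided by $ab$, the ratio $f/\mu$ is divided by $a$, and $\sigma(r)$ becomes $ab\,\sigma(br)$. In particular, Theorem \ref{thm:max} is invariant under these rescalings.

\begin{definition}\label{def:per}
A \emph{periodic potential} is a convex function $\varphi$ on $\R^n$ such that $\varphi-|x|^2/2$ is $\mathbb Z^n$-periodic. It is \emph{regular} if it is smooth and $D^2\varphi>0$. We set
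\[
\omega(r)=\omega_\varphi(r)=\sup_{x\in\R^n,\ |z|=r}\frac{\varphi(x+z)+\varphi(x-z)-2\varphi(x)}r .
\]
\end{definition}

By convexity, $\omega$ is nondecreasing. Since $\varphi(x\pm e_i)-\varphi(x)=\pm x_i+1/2$, convexity also gives $|D_i\varphi-x_i|\leq1/2$. Hence
\begin{equation}\label{basic}
r\leq\omega(r)\leq r+\sqrt n,\qquad \delta(x+z,x)\leq|z|\,\omega(|z|),\qquad \delta(x+e_i,x)\leq1 .
\end{equation}
The lower bound for $\omega$ follows by averaging in $x$. The Legendre transform $\varphi^*$ is again a periodic potential. If $\varphi$ is regular, then $D\varphi$ is a diffeomorphism of $\T^n$ which carries $\mu$ to Lebesgue measure, so $\mu(\T^n)=1$.

Fix a smooth radial convex function $\theta$ on $\R^n$ such that $\theta=0$ in $B_1$, $D^2\theta>0$ outside $\overline{B_1}$, and $D\theta(x)=x$ outside $B_3$.

\begin{lemma}[Periodic extension]\label{lem:per}
Let $\varphi$ be a potential on $B_2$ with $|\varphi|+|D\varphi|\leq1$, and let $\sigma$ be the modulus of continuity of $D\varphi$. There is a regular periodic potential $\tilde\varphi$, equal to $c\varphi(8x)$ in $B_{1/8}$, such that
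\[
\omega_{\tilde\varphi}(r)\leq C(r+\sigma(r)),\qquad
\int_{\T^n}\tilde\mu^{-q}\,dx\leq C(n,q)\Big(1+\int_{B_2}\mu^{-q}\,dx\Big).
\]
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(B_{7/4})$ with $0\leq\chi\leq1$ and $\chi=1$ in $B_{5/4}$. Put $\hat\varphi=\theta+c_1\chi\varphi$. Since $D^2(\chi\varphi)\geq-CI$, for small $c_1$ we have $D^2\hat\varphi\geq cI$ outside $B_{5/4}$. Inside $B_{5/4}$ we have $D^2\hat\varphi\geq c_1D^2\varphi$. The function $\hat\varphi(8x)/64-|x|^2/2$ is constant near the boundary of $[-\frac12,\frac12]^n$, and its periodic extension defines $\tilde\varphi$. The integral bound follows.

For $|z|\leq1/8$, the second difference of $\chi\varphi$ with step $z$ equals $\chi$ times that of $\varphi$, up to $O(|z|^2)$. As $\sigma$ is subadditive, this bounds $\omega_{\tilde\varphi}(r)$ for $r\leq1/64$. For larger $r$ use \eqref{basic}.
\end{proof}

We will use the following known results. The first is Aleksandrov's maximum principle \cite[Theorem 3.12]{Le24} combined with John's lemma.

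\begin{theorem}\label{thm:alex}
If $K\subset\R^n$ is a bounded convex domain and $v\in C^1(K)\cap C(\overline K)$ is convex and vanishes on $\partial K$, then $|\min v|^n\leq C|K|\,|Dv(K)|$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 5]{CG}}]\label{thm:CG}
For $\varphi$ as in Corollary \ref{cor:harnack}, nonnegative solutions of $Lv=0$ in $S(x_0,t)$ satisfy $\sup_{S(x_0,\tau t)}v\leq C\inf_{S(x_0,\tau t)}v$. Here $C$ and $\tau\in(0,1)$ depend only on $n$ and the constants in \eqref{Ainf}.
\end{theorem}

\begin{theorem}[\cite{Co,C90}]\label{thm:OT}
Every probability measure on $\T^n$ is the Monge-Amp\`ere measure of a periodic potential, which is unique up to a constant. The potential is regular if the measure has a smooth positive density.
\end{theorem}

\section{Global Estimates}\label{s:global}

Until the proof of Theorem \ref{thm:max}, $\varphi$ is a regular periodic potential. Let $\X$ be the space of functions $g$ which lie in $W^{2,s}(\T^n)$ for all $s<\infty$ and have $Lg\in L^\infty$. Such a function is $C^1$ and twice differentiable almost everywhere. Also $Dg$ and $D^2g$ vanish almost everywhere on $\{g=0\}$. Every bounded function with zero $\mu$-mean equals $Lg$ for some $g\in\X$.

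For $h\in\X$ and $a>0$, define the contact set
\[
\Gamma_a(h)=\big\{x: h(y)\geq h(x)+Dh(x)\cdot(y-x)-a\,\delta(y,x)\ \text{ for all }y\in\R^n\big\}.
\]
It is closed and periodic, and it increases with $a$. If $x\in\Gamma_a(h)\cap\Gamma_a(-h)$, then
\begin{equation}\label{two}
|h(y)-h(x)-Dh(x)\cdot(y-x)|\leq a\,\delta(y,x)\ \text{ for all }y,\qquad |Dh(x)|\leq\sqrt n\,a .
\end{equation}
The second inequality follows from the first with $y=x+e_i$.

\begin{lemma}\label{lem:contact}
If $h\in\X$, $|Lh|\leq1$ and $a\geq2$, then
\[
\mu(\T^n\setminus\Gamma_a(h))\leq\frac2{a^2}\int_{\T^n}(Lh)^2\,d\mu .
\]
\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma_a(h)$, and regard $T_a=D\varphi+Dh/a$ as a map of $\T^n$. For each $p\in\R^n$, the function $\varphi+h/a-p\cdot x$ attains its minimum at some $x\in\Gamma$, and $T_a(x)=p$. Thus $T_a(\Gamma)=\T^n$.

Almost everywhere on $\Gamma$ we have $DT_a\geq0$. There the arithmetic-geometric mean inequality gives
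\begin{equation}\label{jac}
0\leq\det DT_a\leq\mu\Big(1+\frac{Lh}{na}\Big)^n\leq\mu\,e^{Lh/a}.
\end{equation}
This holds for every $a>0$. The area formula applies because $T_a\in W^{1,s}$ with $s>n$. Using $e^t\leq1+t+t^2$ for $|t|\leq1$, we get
\[
1\leq\mu(\Gamma)+\frac1a\int_\Gamma Lh\,d\mu+\frac1{a^2}\int_{\T^n}(Lh)^2\,d\mu .
\]
Since $\int_{\T^n}Lh\,d\mu=0$, the middle term is at most $\mu(\T^n\setminus\Gamma)/a$. As $a\geq2$, it can be absorbed.
\end{proof}

\begin{lemma}\label{lem:small}
Let $h\in\X$ satisfy $|Lh|\leq1$ and $\mu(\{h\neq0\})\leq m\leq1$. Then $\osc h\leq Cm^{1/n}$, and
\begin{equation}\label{LK}
\int_{\T^n}|Dh|\,d\mu\leq m\Big(\frac{\osc h}r+3\,\omega(r)\Big)\qquad\text{for all }r>0 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:contact}, $\Gamma_3(h)\cap\Gamma_3(-h)$ is nonempty. Hence $\osc h\leq C$ by \eqref{two} and \eqref{basic}. This settles the first claim if $m=1$.

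Let $m<1$, so that $h$ vanishes somewhere and $|h|\leq C$. Suppose that $\min h=h(x_0)=-M<0$. Put $p_0=D\varphi(x_0)$ and $\varrho=\min\{1/2,M/(2\sqrt n)\}$, so $\varrho\geq cM$. For $p\in B_\varrho(p_0)$, let $x$ minimize $\varphi+h-p\cdot x$. Comparing with $x_0$ and applying \eqref{basic} to $\varphi^*$, we find
\[
h(x)\leq-M+\varphi^*(p)-\varphi^*(p_0)-x_0\cdot(p-p_0)\leq-M+\varrho(\varrho+\sqrt n)<0 .
\]
So the image of $\Gamma_1(h)\cap\{h\neq0\}$ under $T_1$ contains $B_\varrho(p_0)$. By \eqref{jac}, $|B_\varrho|\leq em$, and therefore $M\leq Cm^{1/n}$. The same argument applies to $-h$.

For \eqref{LK}, put $\mathsf a(x)=\inf\{a\geq2:x\in\Gamma_a(h)\}$. Taking $y=x+rDh(x)/|Dh(x)|$ in the definition of $\Gamma_a(h)$ gives
\[
|Dh(x)|\leq r^{-1}\osc h+\mathsf a(x)\,\omega(r).
\]
We integrate this over $\{h\neq0\}$. Since $\int(Lh)^2d\mu\leq m$, Lemma \ref{lem:contact} yields
\[
\int_{\{h\neq0\}}\mathsf a\,d\mu\leq2m+\int_2^\infty\frac{2m}{a^2}\,da=3m .\qedhere
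\]
\end{proof}

\begin{lemma}[Truncation]\label{lem:trunc}
For $g\in\X$ and $\lambda>0$ there is $g_\lambda\in\X$ such that
\begin{enumerate}
\item[(i)] $\min g\leq g_\lambda\leq\max g$;
\item[(ii)] $|Lg_\lambda|\leq\lambda$, and $Lg_\lambda=\lambda\sign(g_\lambda-g)$ almost everywhere on $\{g_\lambda\neq g\}$;
\item[(iii)] $\lambda\,\mu(\{g_\lambda\neq g\})\leq\norm{Lg_\lambda}_1\leq\norm{Lg}_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\ee>0$ consider the equation $Lz=\lambda\tanh((z-g)/\ee)$ on $\T^n$. The constants $\min g$ and $\max g$ are a subsolution and a supersolution, so there is a $C^2$ solution $z_\ee$ between them. Integration by parts gives
\[
\int L(z_\ee-g)\,\tanh\big(k(z_\ee-g)\big)\,d\mu\leq0\qquad\text{for }k>0 .
\]
Let $k\to\infty$. Since $Lz_\ee$ has the sign of $z_\ee-g$, we obtain $\norm{Lz_\ee}_1\leq\norm{Lg}_1$.

For fixed $\varphi$, the functions $z_\ee$ are bounded in every $W^{2,s}$. Along a sequence $\ee\to0$ they converge, weakly in these spaces and uniformly, to some $g_\lambda$. On $\{g_\lambda\neq g\}$ we have $Lz_\ee\to\lambda\sign(g_\lambda-g)$ pointwise. This proves (i) and (ii). Then (iii) follows from (ii) and weak lower semicontinuity.
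\end{proof}

\begin{proposition}[Gradient inequality]\label{prop:grad}
Let $0<m\leq1$ and $N\geq1/m$. If $g\in\X$ satisfies $\norm{Lg}_1\leq1$, $|Lg|\leq N$ and $\mu(\{g\neq0\})\leq m$, then
\[
\int_{\T^n}|Dg|\,d\mu\leq C\int_{\frac12N^{-1/(2n)}}^{m^{1/(2n)}}\frac{\omega(r)}r\,dr .
\]
\end{proposition}

\begin{proof}
Put $\lambda_k=2^k/m$, and let $K\geq1$ be the least integer with $\lambda_K>N$. Set $z_0=0$, $z_K=g$, and $z_k=g_{\lambda_k}$ for $0<k<K$. For $0\leq k\leq K$ we then have
\[
|Lz_k|\leq\lambda_k,\qquad\mu(\{z_k\neq g\})\leq1/\lambda_k .
\]
So $h_k=(z_{k+1}-z_k)/(3\lambda_k)$ satisfies $|Lh_k|\leq1$ and $\mu(\{h_k\neq0\})\leq\min\{1,2/\lambda_k\}$. Apply Lemma \ref{lem:small} with $r_k=\frac12\lambda_k^{-1/(2n)}$. Since $\osc h_k\leq Cr_k^2$ and $r_k\leq\omega(r_k)$,
\[
\int|D(z_{k+1}-z_k)|\,d\mu\leq C\omega(r_k)\leq C\int_{r_k}^{2^{1/(2n)}r_k}\frac{\omega(r)}r\,dr .
\]
For $0\leq k<K$ these intervals do not overlap, and they lie in the stated range. Summing over $k$ finishes the proof.
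\end{proof}

For bounded $\ff$, equation \eqref{diveq} has a weak solution $w$ on $\T^n$. It is continuous and unique up to a constant. Testing with $g\in\X$ gives
\begin{equation}\label{dual}
\Big|\int w\,Lg\,d\mu\Big|=\Big|\int\ff\cdot Dg\,dx\Big|\leq\norm{\ff/\mu}_\infty\int|Dg|\,d\mu .
\end{equation}
Let $2Lg$ range over differences of bounded probability densities with respect to $\mu$. Proposition \ref{prop:grad} with $m=1$ then yields
\begin{equation}\label{torus}
\osc w\leq C\norm{\ff/\mu}_\infty\int_0^1\frac{\omega(r)}r\,dr .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Subadditivity gives $\sigma(R)\leq C\mathcal D(R)$. The function $u+n^{-1}\norm{f/\mu}_\infty\delta(\cdot,0)$ is a subsolution with $f=0$, and $0\leq\delta(\cdot,0)\leq R\sigma(R)$ in $B_R$. So we may assume $f=0$.

After rescaling and subtracting an affine function, we may also assume $R=1$, $\sigma(1)=1/6$, $\varphi(0)=0$ and $D\varphi(0)=0$. Then $|\varphi|+|D\varphi|\leq1$ in $B_2$ and $\mathcal D(1)\geq c$. By Lemma \ref{lem:per} and one more rescaling, $\Omega$ becomes a subset of $B_{1/8}$ on which $\varphi$ agrees with a regular periodic potential satisfying $\int_0^1\omega(r)\,dr/r\leq C\mathcal D(1)$.

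Extend $\ff$ by zero, and let $w$ solve \eqref{diveq} on $\T^n$. Then $u-w$ is a subsolution of the homogeneous equation in $\Omega$. The weak maximum principle gives $\sup_\Omega u\leq\sup_{\partial\Omega}u+\osc w$, and we conclude by \eqref{torus}.
\end{proof}

\section{Harnack Inequality and Stability}\label{s:harnack}

\begin{proof}[Proof of Corollary \ref{cor:harnack}]
Let $w\in W^{1,2}_0(S)\cap C(\overline S)$ solve the same equation as $u$. Theorem \ref{thm:max}, applied to $\pm w$, bounds $|w|$. The function $u-w$ solves $L(u-w)=0$, and it is nonnegative by the maximum principle. Apply Theorem \ref{thm:CG} to it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
Put $d=W_\infty(\rho_0,\rho_1)$. The integral in the statement is at least $1$ and $\osc(\varphi_1-\varphi_0)\leq C$, so we may assume $0<d\leq c$.

Choose a probability measure $\pi$ on $\T^n\times\overline{B_d}$ whose images under $(x,z)\mapsto x$ and $(x,z)\mapsto x+z$ are $\rho_0$ and $\rho_1$. For $0\leq t\leq1$, push $\pi$ and $-z\pi$ forward by $x+tz$, and convolve both with the heat kernel at time $\ee$. This produces a smooth positive density $\mu_t$ and a smooth field $\ff_t$ with
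\[
\partial_t\mu_t=\dv\ff_t,\qquad|\ff_t|\leq d\,\mu_t .
\]
Let $\psi_t$ be the regular periodic potential of $\mu_t$ with $\psi_t(0)=0$. By the implicit function theorem it depends smoothly on $t$. The function $w=\partial_t\psi_t$ solves \eqref{diveq} for the potential $\psi_t$, and $(\partial_t\psi_t^*)\circ D\psi_t=-w$.

Let $B,B'\subset\T^n$ be balls of radius $d$. Use \eqref{dual} with $2Lg=|B|^{-1}(1_B-1_{B'})\circ D\psi_t$, and Proposition \ref{prop:grad} with $m=1$ and $N=|B|^{-1}$. We get
\[
\frac1{|B|}\Big|\int_B\partial_t\psi_t^*\,dp-\int_{B'}\partial_t\psi_t^*\,dp\Big|\leq Cd\int_{c\sqrt d}^1\frac{\omega_{\psi_t}(r)}r\,dr .
\]
Put $M=\sup_t\osc(\psi_t-\psi_0)=\sup_t\osc(\psi_t^*-\psi_0^*)$. The function $\psi_t^*-\psi_0^*$ is $\sqrt n$-Lipschitz, and $\omega_{\psi_t}(r)\leq\omega_{\psi_0}(r)+2M/r$. Integrating in $t$, we therefore obtain
\[
M\leq Cd+Cd\int_{c\sqrt d}^1\frac{\omega_{\psi_0}(r)}r\,dr+C\sqrt d\,M .
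\]
The last term is absorbed because $d$ is small.

Finally let $\ee\to0$. By compactness and the uniqueness in Theorem \ref{thm:OT}, $\psi_i\to\varphi_i-\varphi_i(0)$ uniformly for $i=0,1$. Hence $\omega_{\psi_0}\to\omega_{\varphi_0}$ uniformly on $[c\sqrt d,1]$, and the corollary follows.
\end{proof}

\section{Interior H\"older Estimates}\label{s:holder}

We first prove periodic versions of the two parts of Theorem \ref{thm:holder}, and then localize them with Lemma \ref{lem:trunc}. In the next three statements, $\varphi$ is a regular periodic potential with $\int_{\T^n}\mu^{-q}dx\leq A$, and $n$, $q$, $\gamma_0$ are as in that theorem. Constants may now depend on $q$, $A$ and $\alpha$.

\begin{proposition}\label{prop:holder}
If $h\in\X$ and $|Lh|\leq1$, then $[h]_{C^{\gamma_0}(\T^n)}\leq C$.
\end{proposition}

\begin{proof}
Let $0<t=|y-y'|\leq1$ and $E=\{x\in\R^n:\delta(y,x)<t\}$. Since $\delta(y,x)\geq\frac12|x-y|^2-\sqrt n\,|x-y|$, we have $E\subset B_C(y)$. The image
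\[
D\varphi(E)=\{p:\varphi^*(p)+\varphi(y)-p\cdot y<t\}
\]
is a section of $\varphi^*$ of height $t$. Its volume is $\mu(E)$, and $D\varphi^*$ maps it onto $E$. By Theorem \ref{thm:alex} and H\"older's inequality,
\[
t^n\leq C\mu(E)\,|E|\leq C\mu(E)^{1+\frac q{q+1}}\Big(\int_E\mu^{-q}\,dx\Big)^{\frac1{q+1}} .
\]
Thus $\mu(E)\geq ct^\kappa$, where $\kappa=n(q+1)/(2q+1)$.

By Lemma \ref{lem:contact}, the part of $B_C(y)$ outside $\Gamma_a(h)\cap\Gamma_a(-h)$ has $\mu$-measure at most $Ca^{-2}$. For $a=C_1t^{-\kappa/2}$ with $C_1$ large, there is therefore a point $x\in E\cap\Gamma_a(h)\cap\Gamma_a(-h)$. The function $\delta(\cdot,x)$ is $C$-Lipschitz on $B_1(y)$, so $\delta(y',x)\leq Ct$. Now \eqref{two} gives
\[
|h(y)-h(y')|\leq t\,|Dh(x)|+a\,\delta(y,x)+a\,\delta(y',x)\leq Ct^{1-\kappa/2}=Ct^{\gamma_0}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:interp}
Suppose that $\omega(r)\leq Ar^\alpha$ for $r\leq1$. If $g\in\X$ and $\norm{Lg}_1\leq1$, then
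\[
\int_{\T^n}|Dg|\,d\mu\leq C\norm g_1^{\alpha^2/(16n)} .
\]
\end{lemma}

\begin{proof}
Put $s=\norm g_1^{1/2}$ and $\lambda=s^{-\alpha/4}$. By Proposition \ref{prop:grad} we may assume $0<s\leq1$. Let $\vartheta$ be smooth, odd, nondecreasing and concave on $[0,\infty)$, with $\vartheta(t)=t$ for $|t|\leq s$ and $|\vartheta|\leq2s$. The function $\beta(t)=\int_0^t|\vartheta''|$ is bounded by $1$. Hence
\[
\int|\vartheta''(g)|\,\Phi Dg\cdot Dg\,dx=-\int\beta(g)\,Lg\,d\mu\leq1 ,
\]
and so $\norm{L(\vartheta(g))}_1\leq2$.

Let $z=(\vartheta(g))_\lambda$ be the truncation from Lemma \ref{lem:trunc}. Then $\osc z\leq4s$. Inequality \eqref{LK} for $z/\lambda$, with $m=1$ and $r=s^{1/2}$, gives
\[
\int|Dz|\,d\mu\leq4s^{1/2}+3A\lambda s^{\alpha/2}\leq Cs^{\alpha/4}.
\]
On the other hand, $\norm{L(g-z)}_1\leq3$ and
\[
\mu(\{g\neq z\})\leq\mu(\{|g|>s\})+2/\lambda\leq s+2/\lambda\leq3/\lambda .
\]
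Proposition \ref{prop:grad} therefore yields $\int|D(g-z)|\,d\mu\leq C\lambda^{-\alpha/(2n)}=Cs^{\alpha^2/(8n)}$.
\end{proof}

\begin{proposition}\label{prop:holderdiv}
Suppose that $\omega(r)\leq Ar^\alpha$ for $r\leq1$. If $w$ solves \eqref{diveq} on $\T^n$, then $[w]_{C^\gamma(\T^n)}\leq C\norm{\ff/\mu}_\infty$, where $\gamma=\alpha^2\gamma_0/(16n)$.
\end{proposition}

\begin{proof}
Let $0<t=|y-y'|\leq1$. Take bounded probability densities $f_1,f_2$ with respect to $\mu$, supported within distance $t$ of $y$ and $y'$ respectively. Let $g\in\X$ satisfy $2Lg=f_1-f_2$ and $\int g\,d\mu=0$. Let $h\in\X$ solve $Lh=\sign g-\int\sign g\,d\mu$. By Proposition \ref{prop:holder},
\[
\norm g_1=\int g\,Lh\,d\mu=\frac12\int h\,(f_1-f_2)\,d\mu\leq Ct^{\gamma_0}.
\]
Then \eqref{dual} and Lemma \ref{lem:interp} give $|\int w(f_1-f_2)\,d\mu|\leq C\norm{\ff/\mu}_\infty t^\gamma$. Let the supports of $f_1$ and $f_2$ shrink to $y$ and $y'$.
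\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
By Lemma \ref{lem:per}, we may regard $B_1$ as a subset of a torus on which the preceding results hold. The rescaling involved changes only the constants, and we omit it from the notation.

(a) Here $u\in W^{2,s}_{\rm loc}(B_1)$ for all $s<\infty$. Take $\chi\in C_c^\infty(B_1)$ with $0\leq\chi\leq1$ and $\chi=1$ in $B_{3/4}$. Put $g=\chi u\in\X$. We may assume $g\not\equiv0$. Set
\[
M=\frac{\osc g}{t_0},\qquad\lambda=\norm{f/\mu}_\infty+nM .
\]
We claim that $g_\lambda=u$ in $B_{1/2}$.

Fix $x_0\in B_{1/2}$, and consider $v=g_\lambda-g-M\delta(\cdot,x_0)$ in $S=S(x_0,t_0)\subset B_{3/4}$. By Lemma \ref{lem:trunc}(i), $v\leq0$ on $\partial S$. On $S\cap\{v>0\}$ we have $g_\lambda>g$, so $Lv=\lambda+f/\mu-nM\geq0$ there. The maximum principle \cite[Theorem 9.1]{GT} gives $v\leq0$ in $S$. In particular $g_\lambda(x_0)\leq g(x_0)$. The reverse inequality is proved in the same way.

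Part (a) now follows from Proposition \ref{prop:holder}, applied to $g_\lambda/\lambda$.

(b) The periodic extension satisfies $\omega(r)\leq Cr^\alpha$ for $r\leq1$. Let $w$ be the solution on the torus, with zero mean, of
\[
\dv(\Phi Dw)=\dv\big((\ff-u\bbb)1_{B_1}\big).
\]
Proposition \ref{prop:holderdiv} bounds $\norm w_{C^\gamma}$. In $B_1$ we have $-\dv(\Phi D(u-w))=f$, so part (a) applies to $u-w$.
\end{proof}

\section{Sharpness of the Hypotheses}\label{s:examples}

\subsection{Proof of Theorem \ref{thm:sharp}(a)}
We use a potential whose graph contains a flat square, in the spirit of the examples of Pogorelov and Caffarelli \cite{C93}. A continuous solution would have to satisfy several different elliptic equations on that square.

\emph{Step 1: the potentials.} Write $x=(y,z)\in\R^2\times\R^{n-2}$. For $1<\beta<2$, $|y|<3$ and $w\in\R^{n-2}$, put
\begin{gather*}
\Psi(y,w)=|w|^{\frac\beta{\beta-1}}\Big(1-\ee|y|^2-\ee\frac{w_1}{|w|}y_1y_2\Big),\\
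\varphi_0(y,z)=\sup_w\{z\cdot w-\Psi(y,w)\}.
\end{gather*}
Fix $\ee>0$ so small that $\Psi$ and $D^2_w\Psi$ are comparable to their values for $\ee=0$. Since $\Psi$ is concave in $y$, the function $\varphi_0$ is convex. It is homogeneous of degree $\beta$ in $z$, comparable to $|z|^\beta$, and smooth for $z\neq0$.

With $w=D_z\varphi_0$, we have $D_z^2\varphi_0=(D_w^2\Psi)^{-1}\approx|z|^{\beta-2}I$. The Schur complement of this block in $D^2\varphi_0$ is
\begin{equation}\label{schur}
-D_y^2\Psi=\ee|w|^{\frac\beta{\beta-1}}\begin{pmatrix}2&w_1/|w|\\ w_1/|w|&2\end{pmatrix}\approx|z|^\beta I .
\end{equation}
Thus $\det D^2\varphi_0\approx|z|^{n\beta-2n+4}$. Our hypothesis says that $q(4-n)<n-2$. So $(\det D^2\varphi_0)^{-q}$ is locally integrable if $\beta$ is close to $1$. For $n\geq5$ we take instead $\beta=2-4/n$, which makes the determinant bounded below.

Let $a=1/20$, and let
\[
P(y,z)=(|y_1|-a)^++(|y_2|-a)^++\sum_i|z_i|,\qquad\varphi=\varphi_0+P+\theta(10x).
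\]
At each of the four corners $\xi=(\pm a,\pm a,0)$ we have $\partial\varphi(\xi)=\partial P(\xi)$. So the Monge-Amp\`ere measure of $\varphi$ has an atom of mass $2^{n-2}$ there.

Let $\varphi_j$ be obtained from $\varphi$ by mollifying $\varphi_0+P$ at a scale $\ee_j\to0$. The function $(\det M)^{-q}$ is convex and decreasing on positive matrices. By Jensen's inequality, $\int_{B_2}\mu_j^{-q}dx$ is bounded, and $\mu_j\geq c$ if $n\geq5$. The term $\theta(10x)$ gives the second condition in \eqref{hyp}. The first condition holds after dividing by a constant, which we leave out of the notation.

\emph{Step 2: the solutions.} Fix $g\in C_c^\infty(B_1)$ equal to $y_1y_2/a^2$ in $B_{1/2}$. Let $f_j=g\chi_j$, where $0\leq\chi_j\leq1$ is smooth, equals $1$ at the corners, and is supported within distance $1/j$ of them. Monge-Amp\`ere measures converge weakly under uniform convergence. Hence, if $\ee_j\to0$ fast enough,
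\[
f_j\,\mu_j\rightharpoonup\nu,\qquad\text{where }\int v\,d\nu=2^{n-2}\sum_\xi g(\xi)v(\xi).
\]
Let $-L_ju_j=f_j$ in $B_1$, with $u_j=0$ on $\partial B_1$. Comparison with a multiple of $\sup_{B_1}\varphi_j-\varphi_j$ shows that the $u_j$ are uniformly bounded. Also $\tr\Phi_j\leq\det(I+D^2\varphi_j)$, so $\int_{B_1}\tr\Phi_j\,dx$ is bounded. By the Cauchy--Schwarz inequality, with $C$ independent of $j$,
\[
\Big(\int gf_j\,d\mu_j\Big)^2=\Big(\int\Phi_jDu_j\cdot Dg\,dx\Big)^2\leq C\int u_jf_j\,d\mu_j .
\]
Suppose that $\{u_j\}$ were equicontinuous in $B_{1/2}$. A subsequence would converge locally uniformly there to a continuous function $u$, with
\begin{equation}\label{pos}
\int u\,d\nu>0 .
\end{equation}

\emph{Step 3: the contradiction.} Let $O$ be the set where $|y_1|,|y_2|,|z|<a$ and no coordinate of $z$ vanishes. On compact subsets of $O$, $D^2\varphi_j\to D^2\varphi_0$ smoothly and $f_j=0$ for large $j$. So $u$ solves $\tr((D^2\varphi_0)^{-1}D^2u)=0$ in $O$.

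By homogeneity, $u(y,tz)$ solves the same equation for $0<t<1$. Hence so does its uniform limit $u_0(y)=u(y,0)$, which is therefore smooth in the open square. The $y$-block of $(D^2\varphi_0)^{-1}$ is the inverse of the matrix in \eqref{schur}. Thus
\[
\Delta u_0-\frac{w_1}{|w|}D_{12}u_0=0\qquad\text{in }O .
\]
For fixed $y$, the ratio $w_1/|w|$ takes more than one value as $z$ varies. So $D_{12}u_0=0$ in the square. This gives $\sum_\xi g(\xi)u(\xi)=0$, contradicting \eqref{pos}. \qed

\subsection{Proof of Theorem \ref{thm:sharp}(b)}
We build a degenerate $C^{1,1}$ potential and an explicit solution which gains at least $c\sigma_0(64^{-k})$ across the $k$th of $K$ nested shells. We then regularize. Write $x=(x_1,x')$, $x'=r\vartheta$ with $\vartheta\in\mathbb S^{n-2}$, and $N=n-2\geq1$. Extend $\sigma_0$ by $1$ on $[1,\infty)$. Note that $\sigma_0(s)/s$ is nonincreasing.

\emph{Step 1: a model potential.} Let $H(p)=(1-p)(2+p)$ on $[0,1]$. Fix nonzero functions $\eta\in C_c^\infty(0,1)$ and $\zeta\in C_c^\infty(1,2)$ with $\int_0^1H^N\eta\,dp=0$. Put
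\[
\psi(p,r)=H(p)r^2+\ee\,\eta(p)\sum_{k\in\mathbb Z}64^{-k}\zeta(8^kr),\qquad m=-\psi_{pp},\qquad b=\psi_r .
\]
Fix $\ee>0$ so small that
\begin{equation}\label{mb}
r^2\leq m\leq3r^2,\qquad H\leq b/r\leq3H,\qquad H\leq b_r\leq3H .
\end{equation}
Then
\[
\Theta(s,x')=\max_{0\leq p\leq1}\{ps+\psi(p,|x'|)\}
\]
is convex, and nondecreasing in $s$. Away from the origin it is locally $C^{1,1}$, and the maximizer is $p=\Theta_s$. This maximizer is unchanged under $(s,x')\mapsto(64s,8x')$.

We have $\Theta=2r^2$ for $s\leq r^2$, and $\Theta=s$ for $s\geq3r^2$. In between, $p$ is determined by $s=-\psi_p(p,r)$, and $\Theta_r=b$. There the Hessian is the quadratic form
\begin{equation}\label{metric}
m\,dp^2+b_r\,dr^2+br\,|d\vartheta|^2,\qquad\text{where }dp=(ds+\psi_{pr}\,dr)/m .
\end{equation}
In particular, for $s>0$ we have $0\leq\Theta_s\leq1$, $0\leq\Theta_{ss}\leq3/s$ and $|D^2_{x'}\Theta|\leq C$.

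\emph{Step 2: the potential.} Fix $K\geq1$. Put
\[
s_0=64^{-K-2},\qquad\ell_k=\big(\sigma_0(64^{-k})^2+64^{-k}\big)^{1/2}.
\]
Let $Y$ be the continuous nondecreasing function on $[s_0,\infty)$ defined as follows. It vanishes at $s_0$, equals $\ell_k^2$ on $[64^{-k},13\cdot64^{-k}]$ for $1\leq k\leq K+1$, is constant on $[1/64,\infty)$, and is affine on the remaining intervals. Then
\[
Y(s)\leq C_1^2\big(\sigma_0(s)^2+s\big),\qquad Y'(s)\leq C\big(1+\sigma_0(s)^2/s\big).
\]
Let $\phi$ be the even function whose restriction to $[0,\infty)$ is the inverse of $s\mapsto\int_{s_0}^sY^{-1/2}$. Thus $\phi'^2=Y(\phi)$ and $\phi''=Y'(\phi)/2\geq0$. Since $\ell_k\geq8^{-k}$, the interval $\{\phi\leq1\}$ is bounded independently of $K$. Define the convex $C^{1,1}$ function
\[
\varphi(x)=\Theta(\phi(x_1),x').
\]

We check its modulus. Step 1 gives $|D_1\varphi|\leq|\phi'|$ and $0\leq D_{11}\varphi\leq C(1+\sigma_0(\phi)^2/\phi)$. Let $0<d\leq1$. On the interval $J=\{|\phi'|\leq2C_1\sigma_0(d)\}$, the oscillation of $D_1\varphi$ is at most $C\sigma_0(d)$. Outside $J$, either $\sigma_0(\phi)^2\leq\phi$, or else $\sigma_0(\phi)>\sigma_0(d)$ and hence $\phi>d$. In both cases $D_{11}\varphi\leq C\sigma_0(d)/d$.

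So second differences of step $d$ in the direction $e_1$ are at most $Cd\sigma_0(d)$. In directions orthogonal to $e_1$ they are at most $Cd^2\leq Cd\sigma_0(d)$. By convexity,
\[
0\leq\delta(x+z,x)\leq C|z|\sigma_0(|z|)\qquad\text{for }|z|\leq1/2 .
\]
Since $\delta(\cdot,x)$ is convex, it follows that $D\varphi$ has modulus of continuity at most $C\sigma_0$ on $[0,1]$.

\emph{Step 3: the solution.} For small $\tau$ put
\[
E(\tau)=\frac{\int_0^1(H+\tau\eta)^N\eta\,dp}{\int_0^1(H+\tau\eta)^N\,dp},\qquad
G(r)=\int_r^\infty\zeta'(t)\,E\Big(\frac{\ee\zeta'(t)}{2t}\Big)\,dt .
\]
The numerator of $E$ is strictly increasing and vanishes at $0$. Hence $G$ equals a constant $c_0>0$ on $[0,1]$, and $G=0$ on $[2,\infty)$.

Let $\chi$ be smooth, with $\chi=1$ on $(-\infty,12]$ and $\chi=0$ on $[13,\infty)$. With $p=\Theta_s(\phi(x_1),x')$, define
\[
W_k(p,r)=\eta(p)\zeta(8^kr)+G(8^kr),\qquad u_k=\ell_kW_k(p,r)\,\chi(64^k\phi),\qquad u=\sum_{k=1}^Ku_k .
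\]
The function $u$ is Lipschitz and supported in $\{\phi\leq1,\ r\leq1/4\}$. We claim that
\begin{equation}\label{exact}
\dv(\Phi Du)=\dv\ff\quad\text{weakly in }\R^n,\qquad\text{for some }\ff\text{ with }|\ff|\leq C\mu .
\end{equation}

On $\{\phi>3r^2\}$, the Hessian of $\varphi$ has rank at most one. So $\Phi=0$ there, because $n\geq3$. On $\{\phi<r^2\}$, the matrix $\Phi$ is a multiple of $e_1\otimes e_1$ and $D_1u_k=0$. It follows that $\Phi Du_k$ vanishes almost everywhere outside the two cells
\[
Q_k^\pm=\{\pm x_1>0,\ r^2<\phi<3r^2,\ 1<8^kr<2\}.
\]
In $Q_k^\pm$ we have $\phi'=\pm\ell_k$ and $u_k=\ell_kW_k$. Use $(p,r,\vartheta)$ as coordinates there. The Hessian of $\varphi$ is the form \eqref{metric}, and for a smooth test function $g$,
\[
d\mu=\ell_k\,b^Nb_r\,dp\,dr\,d\vartheta,\qquad D_1g=\pm\ell_k\,g_p/m .
\]
Write $W=W_k$, and put $X(p,r)=\int_0^pb^NW_r\,dp'$. The definition of $G$ says precisely that $X(1,r)=0$. So $X$ vanishes on the boundary of the $(p,r)$-rectangle, and $\iint X_pg_r=\iint X_rg_p$. Therefore
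\[
\int_{Q_k^\pm}\Phi Du_k\cdot Dg\,dx
=\ell_k^2\int\Big(\frac{b^Nb_r}mW_pg_p+X_pg_r\Big)dp\,dr\,d\vartheta
=\pm\int_{Q_k^\pm}V\,D_1g\,d\mu ,
\]
where $V=W_p+mX_r/(b^Nb_r)$.

Writing $X=-\int_p^1b^NW_r\,dp'$ and using \eqref{mb}, we find
\[
|X_r|\leq Cr^{N-2}(1-p)^{N+1},\qquad b^Nb_r\geq r^N(1-p)^{N+1}.
\]
Hence $|V|\leq C$. The cells are disjoint, so \eqref{exact} holds with $\ff=\pm V\mu\,e_1$ in $Q_k^\pm$ and $\ff=0$ elsewhere.

\emph{Step 4: regularization.} The open set
\[
\mathcal M=\{x_1>0,\ r^2<\phi<3r^2,\ r<1/2\}
\]
is connected, and $\Phi$ is locally uniformly positive definite on it. On $\mathcal M$ we have $u=0$ where $r>1/4$, and $u=c_0\sum_{k=1}^K\ell_k$ where $r<8^{-K}$. Both of these parts are nonempty. Choose $R$, independent of $K$, so that $B_R$ contains $\mathcal M$ and the support of $u$.

For $0<\kappa<1$, let $\Phi_\kappa$ and $\mu_\kappa$ belong to $\varphi+\kappa|x|^2/2$. Then $\Phi_\kappa\geq\Phi$ and $\mu_\kappa\geq\mu$. Let $u^\kappa\in W_0^{1,2}(B_R)$ solve $\dv(\Phi_\kappa Du^\kappa)=\dv\ff$. By \eqref{exact}, the difference $v=u^\kappa-u$ satisfies
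\[
\int\Phi_\kappa Dv\cdot Dv\,dx=-\int(\Phi_\kappa-\Phi)Du\cdot Dv\,dx .
\]
Since $0\leq\Phi_\kappa-\Phi\leq\Phi_\kappa$, the Cauchy--Schwarz inequality gives
\[
\int\Phi_\kappa Dv\cdot Dv\,dx\leq\int(\Phi_\kappa-\Phi)Du\cdot Du\,dx\to0\qquad\text{as }\kappa\to0 .
\]
So $Dv\to0$ in $L^2_{\rm loc}(\mathcal M)$. By the Poincar\'e inequality, for small $\kappa$ we have
\[
\norm{u^\kappa}_\infty\geq\frac{c_0}3\sum_{k=1}^K\ell_k .
\]

Fix such a $\kappa$ and mollify $\varphi+\kappa|x|^2/2$. Replace $\ff$ by $\ff/\mu_\kappa$ times the new determinant. The coefficients remain uniformly elliptic, and both they and the data converge boundedly almost everywhere. Hence the solutions converge to $u^\kappa$ in $W_0^{1,2}(B_R)$.

We obtain a potential whose gradient has modulus at most $C\sigma_0$, a field with $|\ff|\leq C\mu$, and a solution with $L^\infty$ norm at least $\frac{c_0}4\sum_{k=1}^K\sigma_0(64^{-k})$. This tends to infinity with $K$. A fixed dilation, followed by multiplication of the solution and the field by $\pm c$, completes the proof. \qed

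\end{document}
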